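\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Strong symplectic foliations on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Novikov's theorem, a closed three-manifold with a taut foliation has infinite fundamental group. Venugopalan showed that the other conclusions of that theorem fail for strong symplectic foliations in dimension five, and conjectured that a closed manifold with such a foliation is nevertheless never simply connected. We disprove the conjecture. In each odd dimension at least five, every finitely presented group is the fundamental group of a closed manifold with a strong symplectic foliation. Moreover, a closed simply connected five-manifold whose second Betti number exceeds a universal constant has a strong symplectic foliation if and only if it is spin$^c$. The examples are built from flat circle bundles and elliptic surfaces.
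\end{abstract}

\maketitle

\section{Introduction}

\subsection{Taut foliations on three-manifolds}
Foliations in this paper are smooth, cooriented and of codimension one. A foliation is \emph{taut} if every leaf meets a closed transversal. In dimension three, tautness has strong consequences for the fundamental group.

\begin{proposition}\label{prop:nov}{\rm(Novikov \cite{Nov})}
Let $\F$ be a taut foliation of a closed three-manifold $X$. Then
\begin{enumerate}
\item the fundamental group of each leaf injects into $\pi_1(X)$,
\item no closed transversal is contractible, and
\item the group $\pi_1(X)$ is infinite.
\end{enumerate}
\end{proposition}

\subsection{Higher dimensions}
Above dimension three, tautness puts no further restriction on a foliated manifold, by work of Meigniez \cite{Mei}. A smaller class was studied by Mart\'inez Torres \cite{MT} under the name of $2$-calibrated foliations. A \emph{strong symplectic form} on a foliated manifold $(X^{2n+1},\F)$ is a closed two-form $\om$ on $X$ that is non-degenerate on the leaves, and $(X,\F,\om)$ is then a \emph{strong symplectic foliation}. On a closed three-manifold such a form exists exactly when $\F$ is taut.

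These foliations are known to be rigid in several ways. Their leaf spaces are those of taut foliations on three-manifolds \cite{MT}, and Gironella, Niederkr\"uger and Toussaint \cite{GNT} proved that they contain no non-trivial Lagrangian vanishing cycles. On the other hand, Venugopalan \cite{Ven} constructed a five-dimensional example in which conclusions (1) and (2) of Proposition \ref{prop:nov} both fail. That example has a compact leaf and infinite fundamental group, and a weak form of conclusion (3) was proposed as the part of Novikov's theorem that should survive.

\begin{conjecture}\label{conj}{\rm(Venugopalan \cite{Ven})}
No closed simply connected manifold carries a strong symplectic foliation.
\end{conjecture}

We show that the conjecture is false, and that there is no restriction at all on the fundamental group. In our examples conclusions (1) and (2) fail at every leaf.

\begin{theorem}\label{thm:group}
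Let $G$ be a finitely presented group and let $n\geq 2$. There is a closed connected manifold $X^{2n+1}$ with $\pi_1(X)\simeq G$ and a strong symplectic foliation on $X$ for which
\begin{enumerate}
\item \label{dense} every leaf is dense,
\item \label{kernel} for every leaf $L$, the kernel of $\pi_1(L)\to\pi_1(X)$ is not finitely generated, and
\item \label{transv} every point lies on a closed transversal that is contractible in $X$.
\end{enumerate}
\end{theorem}

We are not aware of an earlier example with finite fundamental group. In dimension five we can also say which simply connected manifolds occur, once the second Betti number is large. Recall that an oriented manifold is spin$^c$ if its class $w_2$ has an integral lift.

\begin{theorem}\label{thm:five}
There is a constant $b$ with the following property. A closed simply connected five-manifold $M$ with $b_2(M)\geq b$ has a strong symplectic foliation if and only if it is spin$^c$. In that case the foliation can be chosen to satisfy \eqref{dense}--\eqref{transv} of Theorem \ref{thm:group}.
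\end{theorem}

The constant does not depend on the torsion in $H_2(M)$. For example, the connected sum of $k$ copies of $\bS^2\times\bS^3$ has a strong symplectic foliation for every $k\geq b$.

Results of this kind were known for \emph{weak} symplectic foliations, where the leafwise form need not extend to a closed form. Ibort and Mart\'inez Torres \cite{IMT} realized all finitely presented groups in that setting, and Mitsumatsu \cite{Mit} found an example on $\bS^5$, which was made taut in \cite{GNT}. These foliations of $\bS^5$ are not strong.

Our method descends from Gompf's construction \cite{Gompf} of symplectic four-manifolds with prescribed fundamental group, in which a loop is placed on a symplectic torus and killed by a sum with an elliptic surface. In a foliation the sum has to be performed along a closed transversal family of tori. It kills loops in the leaves but leaves the transverse circle alive. We get around this in two steps. First, we show how to kill a loop on a torus whose holonomy is the identity only on an interval. We attach a handle to the leaves and give it holonomy inside that interval, so that a loop of the handle can serve as the transverse circle. This develops an idea of \cite{Ven}, where a transversal is produced by giving holonomy to a loop in a leaf. Second, we start from a flat circle bundle of Euler number $\pm1$, in which the fiber is a product of commutators of loops in leaves. Flat circle bundles, foliated sums, and regluing by Dehn twists all appear as sources of strong symplectic foliations in \cite{MT}.

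The surgery that kills loops is developed in Section \ref{sec:surgery}. Both theorems are proved in Section \ref{sec:examples}.

\section{Surgery along tubes}\label{sec:surgery}

The main result of this section is Proposition \ref{prop:kill}. We first describe the regions in which surgery takes place, and the foliated version of Gompf's sum. Homology is taken with integer coefficients. We write $\bS^1=\R/\Z$, we use coordinates $(x,y)$ on $\bT^2=\bS^1\times\bS^1$, and $\bD_\eps$ is the open disk of radius $\eps$ with its standard area form $\om_\bD$. A coordinate and the loop along which it varies are denoted by the same letter.

Let $(N,\om_N)$ be a symplectic manifold and $\rho:\pi_1(N)\to\Diff_+(\bS^1)$ a homomorphism. The \emph{flat circle bundle with holonomy} $\rho$ is
\[N_\rho:=(\widetilde N\times\bS^1)/\pi_1(N).\]
It is foliated by the images of $\widetilde N\times\{s\}$, and the pullback of $\om_N$ is a strong symplectic form. Its universal cover is $\widetilde N\times\R$, and so
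\begin{equation}\label{eq:pi1}
\pi_1(N_\rho)=\{(\gamma,f):\gamma\in\pi_1(N),\ f\in\Diff(\R)\text{ is a lift of }\rho(\gamma)\}.
\end{equation}
The class of the fiber is $z=(1,\tau_1)$, where $\tau_a$ denotes translation by $a$. If $h\in\Diff_+(\bS^1)$ has a fixed point, it has exactly one lift with fixed points, which we denote by $\tilde h$. If $\rho(\gamma)=h$, then each fixed point of $h$ gives a lift of $\gamma$ to a loop in a leaf, and the class of this loop is $(\gamma,\tilde h)$.

\begin{definition}
Let $h\in\Diff_+(\bS^1)$ have a fixed point. An \emph{$h$-tube} in a five-dimensional strong symplectic foliation is an open set that is identified, together with its foliation and two-form, with the flat circle bundle over $(\bT^2\times\bD_\eps,\,dx\wedge dy+\om_\bD)$ whose holonomy is $h$ along $x$ and $\Id$ along $y$. The \emph{leafwise loops} of the tube are $(x,\tilde h)$ and $(y,\Id)$. If $h=\Id$, the tube is $\bS^1_\theta\times\bT^2\times\bD_\eps$ with leaves $\{\theta=\text{const}\}$, and we call it a \emph{product tube}.

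We say that $h$ is \emph{admissible} if it is the identity on some non-empty open arc and $h\neq\Id$.
\end{definition}

\begin{definition}
A \emph{summand} is a closed symplectic four-manifold $E$ together with a symplectic torus $T\subset E$ of area one, with trivial normal bundle and simply connected complement. The complement of a small open tubular neighborhood of $T$ is denoted by $E^\circ$.
\end{definition}

An elliptic K3 surface with a section, a regular fiber $T$, and a suitably scaled K\"ahler form is a spin summand. Indeed, the surface is simply connected, and the section provides a disk bounding the meridian of $T$.

The next lemma is Gompf's sum \cite{Gompf} multiplied by a circle. The foliated sum in \cite{MT} is stated for submanifolds with simply connected leaves, so we include a proof.

\begin{lemma}\label{lem:sum}{\rm(Sum along product tubes)}
Let $X$ be a compact connected five-manifold, possibly with boundary, with a strong symplectic foliation. Let $U_j$ be finitely many disjoint product tubes in its interior, and let $(E_j,T_j)$ be summands. Let $X^\circ$ be the complement of sufficiently thin subtubes, and let $\theta_j,x_j,y_j,\mu_j$ be the coordinate circles of the $j$-th new boundary component $\bS^1\times\bT^2\times\partial\bD$. Then the foliation and the form extend from $X^\circ$ to a strong symplectic foliation on a manifold
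\[X'=X^\circ\cup\bigcup_j(\bS^1\times E_j^\circ),\]
which is the product structure on each $\bS^1\times E_j^\circ$. The following hold.
\begin{enumerate}
\item \label{sum1} The group $\pi_1(X')$ is the quotient of $\pi_1(X)$ by the normal closure of the loops $x_j,y_j$.
\item \label{sum2} Let $\Theta\subset H_2(X^\circ)$ be generated by the tori $\theta_j\times x_j$, $\theta_j\times y_j$, $\theta_j\times\mu_j$. Inclusion induces an injection $H_2(X^\circ)/\Theta\to H_2(X')$ with free cokernel. The number $b_2(X')-\sum_j b_2(E_j)$ does not depend on the summands or their gluing.
\item \label{sum3} If $X$ and all $E_j$ are spin, the gluing can be chosen so that $X'$ is spin.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\eps$, the symplectic neighborhood theorem identifies a neighborhood of $T_j$ with $(\bT^2\times\bD_\eps,dx\wedge dy+\om_\bD)$. The identification can induce any homotopy class of trivialization of the normal bundle. Remove the core $\bS^1\times\bT^2\times\{0\}$ of $U_j$, and glue in $\bS^1\times(E_j\setminus T_j)$ by the product of the identity of $\bS^1\times\bT^2$ with the area-preserving map
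\[\iota:\bD_\eps\setminus\{0\}\to\bD_\eps\setminus\{0\},\qquad (r,\phi)\mapsto(\sqrt{\eps^2-r^2},-\phi).\]
The gluing matches both the foliations and the two-forms.

The map $\pi_1(\bS^1\times\partial E_j^\circ)\to\pi_1(\bS^1\times E_j^\circ)=\Z$ is onto, and its kernel is generated by $x_j,y_j,\mu_j$. Since $\pi_1(X)$ is obtained from $\pi_1(X^\circ)$ by killing the $\mu_j$, van Kampen's theorem gives \eqref{sum1}.

For \eqref{sum2}, we use that $E_j^\circ$ is simply connected and has connected boundary. By duality, the groups $H_i(E_j^\circ,\partial E_j^\circ)$ vanish for $i=1,3$. For $i=2$ the group is free and maps onto $H_1(\partial E_j^\circ)$, and its rank is $b_2(E_j)+1$ because $\chi(E_j^\circ)=\chi(E_j)$. By excision and the K\"unneth formula, the image of $H_3(X',X^\circ)\to H_2(X^\circ)$ is $\Theta$, and there is an exact sequence
\[0\to H_2(X^\circ)/\Theta\to H_2(X')\to\bigoplus_jH_2(E_j^\circ,\partial E_j^\circ)\to H_1(X^\circ).\]
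The image of the last map is generated by the loops $x_j,y_j,\mu_j$, whatever the summands are. This proves \eqref{sum2}.

For \eqref{sum3}, both $X$ and $E_j$ induce spin structures on $\bT^2\times\bD_\eps$. Changing the trivialization of the normal bundle of $T_j$ by a map $\bT^2\to SO(2)$ changes the second structure by the class of that map in $H^1(\bT^2;\Z/2)$. So we can make the two agree. They are then matched by the gluing, since $\iota$ preserves the spin structure that extends over the disk. Finally, we give the factor $\bS^1$ the spin structure that it has in $U_j$.
\end{proof}

\begin{lemma}\label{lem:dense}{\rm(Density of leaves)}
Suppose that foliated manifolds $X$ and $X'$ have an open foliated subset $O$ in common. Suppose that every leaf of $X$ is dense and meets $O$ in a connected subset of the leaf, and that every leaf of $X'$ meets $O$. Then every leaf of $X'$ is dense.
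\end{lemma}

\begin{proof}
The leaves of $O$ are dense in $O$. A non-empty open union of leaves of $X'$ meets $O$, so it contains $O$, and so it equals $X'$. Hence the complement of the closure of a leaf is empty.
\end{proof}

We now pass from product tubes to $h$-tubes. Let $P$ be the torus with coordinates $(p,q)\in\bS^1\times\bS^1$ with a small open disk about $(\frac12,\frac12)$ removed. It contains the curves $\gamma_p=\{q=0\}$ and $\gamma_q=\{p=0\}$. Put $V:=\bT^2\times P$.

\begin{proposition}\label{prop:kill}{\rm(Killing the leafwise loops of a tube)}
Let $X$ be a closed connected five-manifold with a strong symplectic foliation, and let $U\subset X$ be an $h$-tube with $h$ admissible. One can replace a thinner subtube of $U$ by a compact manifold $C$ so that the result $X'$ has a strong symplectic foliation, equal to the given one outside $C$, with the following properties.
\begin{enumerate}
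\item \label{kill1} The group $\pi_1(X')$ is the quotient of $\pi_1(X)$ by the normal closure of the leafwise loops of $U$.
\item \label{kill2} The torsion subgroups of $H_2(X')$ and $H_2(X)$ are isomorphic.
\item \label{kill3} If all leaves of $X$ are dense, then so are all leaves of $X'$.
\item \label{kill4} There is a closed transversal in $C$ that is contractible in $C$. There is also a region $V\times I\subset C$, with $I$ an open interval, which is foliated by the slices $V\times\{s\}$ and in which all loops are contractible in $C$.
\end{enumerate}
The last step in the construction of $X'$ is a sum along three product tubes, with arbitrary summands. If $X$ and the summands are spin, then $X'$ can be taken to be spin.
\end{proposition}

\begin{proof}
\emph{Step 1: Adding a handle.}
Choose open arcs $I$ and $J'$ with disjoint closures on which $h$ is the identity. Choose $h'\in\Diff_+(\bS^1)$ that moves every point of $J'$ and no other point. Let $J$ be a component of $\{s:h(s)\neq s\}$. The maps $h$ and $h'$ commute, so the assignment
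\[x\mapsto h,\qquad y\mapsto\Id,\qquad p\mapsto hh',\qquad q\mapsto h\]
defines a flat circle bundle $C_0\to V$. Its holonomy along $\partial P$ is $[hh',h]=\Id$.

Let $U'\subset U$ be the closed subtube of radius $\eps/2$. Identify a collar of $\partial P$ with a collar of the boundary of the disk of radius $\eps/2$, preserving orientations. Choose an area form $\om_P$ on $P$ that equals $\om_\bD$ on this collar and equals $dp\wedge dq$ near $\gamma_p\cup\gamma_q$. Give $C_0$ the pullback of $dx\wedge dy+\om_P$. The flat bundles $C_0$ and $U'$ are isomorphic over the collar. Replacing $U'$ by $C_0$ therefore gives a strong symplectic foliation.

\emph{Step 2: Three product tubes.}
The arcs $I$, $J$, $J'$ are invariant under the holonomy, and so they define disjoint open subbundles of $C_0$. The first is a product $V\times I$ foliated by slices. It will not be altered.

There is a diffeomorphism $J\simeq\R$ that conjugates $h|_J$ to $\tau_1$, and likewise for $h'|_{J'}$. The holonomy then acts on $J$ and $J'$ as translation by the periods of the closed forms
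\[\alpha=dx+dp+dq\qquad\text{and}\qquad\alpha'=dp\]
on $V$, respectively. Subtracting a primitive of $\alpha$ or $\alpha'$ on $\widetilde V$ from the coordinate on $\R$ gives a function $t$ that descends to the subbundle. Thus each of the two subbundles is $V\times\R_t$, foliated by the kernel of $dt+\alpha$ or of $dt+\alpha'$. Consider the disjoint three-tori
\begin{align*}
W_1&=\{q=0,\ t=0\}\quad\text{in the subbundle with fiber }J',\\
W_2&=\{q=0,\ t=0\}\quad\text{in the subbundle with fiber }J,\\
W_3&=\{p=0,\ t=1\}\quad\text{in the subbundle with fiber }J.
\end{align*}
Near $W_1$ put $\theta=t+p$, and near $W_2$ and $W_3$ put $\theta=t+x+p+q$. In each case $\theta$ takes values in $\bS^1$, and the foliation is $\ker d\theta$. We use $\theta$ as a coordinate in place of $p$ near $W_1$ and $W_2$, and in place of $q$ near $W_3$. Substituting in $\om=dx\wedge dy+dp\wedge dq$ gives
\begin{align*}
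\om&=dx\wedge dy+dq\wedge dt-dq\wedge d\theta&&\text{near }W_1,\\
\om&=dx\wedge d(y-q)+dq\wedge dt-dq\wedge d\theta&&\text{near }W_2,\\
\om&=dx\wedge d(y+p)+dt\wedge dp+dp\wedge d\theta&&\text{near }W_3.
\end{align*}
The last term in each line has the form $df\wedge d\theta$ for a real function $f$. Subtract from $\om$ the form $d(\chi f)\wedge d\theta$, where $\chi$ is a cutoff function equal to $1$ near $W_j$. This form is exact and vanishes on the leaves, so $\om$ remains a strong symplectic form. After this change, $W_j$ is the core of a product tube $U_j$. Its torus coordinates are $(x,y)$, $(x,y-q)$, $(x,y+p)$, and its disk coordinates are $(q,t)$, $(q,t)$, $(t-1,p)$, for $j=1,2,3$ respectively.

We define $C$ by applying Lemma \ref{lem:sum} to $C_0$ and the tubes $U_1,U_2,U_3$.

\emph{Step 3: The fundamental group.}
The bundle $C_0\to V$ has four disjoint sections: one given by a point of $I$, and three given by the values of $t$ that define the $W_j$. Trivialize the bundle so that these sections are constant, and so that near the last three $t$ is an affine function of the circle coordinate. Then
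\[C_0=\bT^2\times Z,\qquad Z=P\times\bS^1,\qquad U_j=\bT^2\times\nu(\kappa_j).\]
Here $\nu(\kappa_j)$ is a tubular neighborhood of a knot $\kappa_j\subset Z$. The knots $\kappa_1,\kappa_2,\kappa_3$ are copies of $\gamma_p,\gamma_p,\gamma_q$ at three different heights in $\bS^1$. The circle $\theta_j$ of $U_j$ is the longitude $\lambda_j$ obtained by pushing $\kappa_j$ off within $P$.

The group $\pi_1(C_0)=\pi_1(V)\times\Z$ is generated by $x,y,p,q$ and the fiber $z$. Holding $\theta$ fixed in the formulas of Step 2, we find that the leafwise loops of $U_1$, $U_2$, $U_3$ are
\[x,\ y;\qquad xp^{-1},\ y;\qquad xq^{-1},\ y.\]
By Lemma \ref{lem:sum}, $\pi_1(C)$ is infinite cyclic and generated by $z$. The group $\pi_1(\partial C)=\Z^4$ has basis $x,y,\mu,z$, where $\mu=\partial P$. It maps onto $\pi_1(C)$, with kernel generated by $x,y,\mu$. Under the identification $\partial C=\partial U'$, the loops $x,y$ are the leafwise loops of $U$ and $\mu$ is its meridian. Van Kampen's theorem now gives \eqref{kill1}.

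All of $\pi_1(V)$ dies in $C$. The closed transversal $\theta_1$ is homotopic to $p$, so it is contractible in $C$. This proves \eqref{kill4}.

\emph{Step 4: Homology.}
We claim that
\begin{equation}\label{eq:claim}
H_2(C)\text{ is free},\qquad\ker\big(H_2(\partial C)\to H_2(C)\big)=\langle\mu\times x,\ \mu\times y,\ \mu\times z\rangle.
\end{equation}
Let $Z^\circ$ be the complement of the $\nu(\kappa_j)$ in $Z$, and let $\mu_j$ be the meridians. The group $H_2(Z)$ has basis $\gamma_p\times\bS^1$, $\gamma_q\times\bS^1$. The intersection numbers of these tori with $(\kappa_1,\kappa_2,\kappa_3)$ are $\pm(0,0,1)$ and $\pm(1,1,0)$. The exact sequence of the pair $(Z,Z^\circ)$ therefore shows that
\begin{itemize}
\item $H_2(Z^\circ)$ is generated by the three tori $\lambda_j\times\mu_j$, and
\item $H_1(Z^\circ)$ is free with basis $\lambda_1,\lambda_3,\mu_1,z$, and $\mu_3=0$ in it.
\end{itemize}
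The longitudes $\lambda_1$ and $\lambda_2$ cobound an annulus parallel to $\gamma_p\times\bS^1$ that misses $\kappa_1$ and $\kappa_2$. So their difference is a multiple of $\mu_3$, and hence $\lambda_1=\lambda_2$ in $H_1(Z^\circ)$.

The loop $x_j$ of $U_j$ is $x$ or $x-\lambda_j$. Hence the subgroup $\Theta\subset H_2(\bT^2\times Z^\circ)$ of Lemma \ref{lem:sum} is generated by the classes $\lambda_j\times x$, $\lambda_j\times y$, $\lambda_j\times\mu_j$. By the K\"unneth formula, $H_2(\bT^2\times Z^\circ)/\Theta$ is free with basis
\[x\times y,\quad x\times z,\quad y\times z,\quad x\times\mu_1,\quad y\times\mu_1.\]
It injects into $H_2(C)$ with free cokernel. So $H_2(C)$ is free, and the boundary classes $x\times y$, $x\times z$, $y\times z$ are independent in it. The class $\mu\times z$ comes from $H_2(Z^\circ)\subset\Theta$. The classes $\mu\times x$ and $\mu\times y$ vanish because $\mu$ bounds a copy of $P$ in $Z^\circ$. This proves \eqref{eq:claim}.

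The tube $U'\simeq\bT^3\times\overline\bD$ also satisfies \eqref{eq:claim}, with the same kernel. Let $X^-$ be the closure of $X\setminus U'$, and let $K\subset H_2(X^-)$ be the image of this kernel. For both $Q=U'$ and $Q=C$, the sequence of the pair $(X^-\cup Q,X^-)$ gives an exact sequence
\[0\to H_2(X^-)/K\to H_2(X^-\cup Q)\to H_2(Q,\partial Q).\]
The last group is $H^3(Q)$, which is torsion-free because $H_2(Q)$ is. So $H_2(X)$ and $H_2(X')$ both have the same torsion as $H_2(X^-)/K$. This proves \eqref{kill2}.

\emph{Step 5: Density and spin structures.}
We apply Lemma \ref{lem:dense} with $O=X\setminus U'$. Removing $U'$ does not disconnect any leaf, since a path in a leaf can be pushed off the codimension two core of $U'$ and then radially out of $U'$. Every leaf of $C_0$ reaches $\partial C_0$. This remains true in $C$, because removing the tubes $U_j$ does not disconnect leaves and the $E_j^\circ$ are connected. This proves \eqref{kill3}.

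A spin structure on $X$ restricts on $\partial U'$ to a product structure that bounds along $\mu$. It therefore extends over $C_0=\bT^2\times P\times\bS^1$. The last assertion follows from Lemma \ref{lem:sum}\eqref{sum3}.
\end{proof}

\section{The examples}\label{sec:examples}

We begin with the holonomy of a flat circle bundle whose fundamental group can be killed by Proposition \ref{prop:kill}. We use the fact that the group of compactly supported $C^\infty$ diffeomorphisms of $\R$ is perfect, which is due to Mather, Thurston and Epstein; see \cite{Thu,Eps}.

\begin{proposition}\label{prop:hol}
For some $g\geq1$ there are admissible diffeomorphisms $h_1,\dots,h_{2g}$ of $\bS^1$ that generate a group containing an irrational rotation and satisfy
\begin{equation}\label{eq:euler}
[\tilde h_1,\tilde h_2]\cdots[\tilde h_{2g-1},\tilde h_{2g}]=\tau_1.
\end{equation}
\end{proposition}

\begin{proof}
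Let $0<a<\frac14$. Choose a diffeomorphism $f_1$ of $\R$ that commutes with $\tau_1$, equals $\tau_a$ on $[0,\frac14]$, and is the identity on $[\frac12,\frac34]$. Then $f_2:=f_1^{-1}\tau_a$ is the identity on $[0,\frac14]$, and $\tau_a=f_1f_2$.

Each $f_i$ is the lift with fixed points of a diffeomorphism that is compactly supported in an open arc $A_i$ whose closure is not all of $\bS^1$. The group of diffeomorphisms compactly supported in $A_i$ is perfect, its non-trivial elements are admissible, and $h\mapsto\tilde h$ is a homomorphism on it. So $\tau_a$ is a product of commutators $[\tilde h,\tilde h']$ with $h,h'$ admissible. Taking powers, the same is true for every $a>0$. Now choose an irrational $a\in(0,1)$, and concatenate such expressions for $\tau_a$ and $\tau_{1-a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
It is enough to treat $n=2$, since taking the product with $\C P^{n-2}$ preserves all the conclusions. Write
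\[G=\langle c_1,\dots,c_k\mid r_1,\dots,r_l\rangle.\]
Let $\Sigma$ be a closed surface of genus $g+k$ with an area form, and with standard generators $a_1,\dots,a_{2g},c_1,d_1,\dots,c_k,d_k$ of its fundamental group. By \eqref{eq:euler}, the assignment $\rho(a_i)=h_i$, $\rho(c_j)=\rho(d_j)=\Id$ defines a flat circle bundle $Y:=\Sigma_\rho$. Let $(u,v)$ be coordinates on a torus with area form $du\wedge dv$, and put
\[X_0:=Y\times\bT^2.\]
This is a flat circle bundle over the symplectic manifold $\Sigma\times\bT^2$. All its leaves are dense, because the holonomy group contains an irrational rotation.

In the notation of \eqref{eq:pi1}, put $\hat a_i=(a_i,\tilde h_i)$, $\hat c_j=(c_j,\Id)$ and $\hat d_j=(d_j,\Id)$. The group $\pi_1(X_0)$ is generated by these elements and by $z,u,v$. Its defining relations are that $z,u,v$ are central and that
\begin{equation}\label{eq:rel}
\prod_{i=1}^g[\hat a_{2i-1},\hat a_{2i}]\ \prod_{j=1}^k[\hat c_j,\hat d_j]=z.
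\end{equation}

Let $w$ run through the words
\[a_1,\dots,a_{2g},\qquad a_1^2,\qquad a_1d_1,\dots,a_1d_k,\qquad a_1r_1,\dots,a_1r_l,\]
and let $\hat w$ be the same word in the lifted generators. In each case $\rho(w)$ is one of the $h_i$ or is $h_1^2$. So it is admissible, and $\hat w=(w,\widetilde{\rho(w)})$.

Represent the words by free loops $w:\bS^1\to\Sigma$. For a generic choice, their graphs are pairwise disjoint curves in the three-manifold $\Sigma\times\bS^1_u$. The tori
\[T_w:=\{(w(u),u,v)\}\subset\Sigma\times\bT^2\]
are then pairwise disjoint and have trivial normal bundles. The symplectic form restricts to $du\wedge dv$ on each of them. By the symplectic neighborhood theorem, the part of $X_0$ over a small neighborhood of $T_w$ is a $\rho(w)$-tube. Up to conjugacy, its leafwise loops are $\hat wu$ and $v$.

Apply Proposition \ref{prop:kill} to each of these disjoint tubes in turn, with K3 summands, and call the result $X$. All leaves of $X$ are dense. The group $\pi_1(X)$ is obtained from $\pi_1(X_0)$ by adding the relations $v=1$ and $\hat wu=1$. The words $a_1$ and $a_1^2$ give $\hat a_1=u=1$. The other words then give
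\[\hat a_i=1,\qquad\hat d_j=1,\qquad r_i(\hat c_1,\dots,\hat c_k)=1,\]
and \eqref{eq:rel} becomes $z=1$. Hence $\pi_1(X)\simeq G$.

It remains to prove \eqref{kernel} and \eqref{transv}. Let $L$ be a leaf, and take a region $V\times I$ as in Proposition \ref{prop:kill}\eqref{kill4}. Since $L$ is dense, it contains infinitely many distinct slices $V\times\{s_i\}$. The $i$-th slice contains a copy $\ell_i$ of the loop $\gamma_p$ and a copy $H_i$ of the closed oriented hypersurface $\bT^2\times\gamma_q$. The intersection numbers in $L$ are $\ell_i\cdot H_j=\pm\delta_{ij}$, so the $\ell_i$ are independent in $H_1(L)$. They are all contractible in $X$. Thus the kernel of $\pi_1(L)\to\pi_1(X)$ has an image of infinite rank in $H_1(L)$, which proves \eqref{kernel}.

By density, $L$ also meets the contractible closed transversal of Proposition \ref{prop:kill}\eqref{kill4}. An isotopy of $X$ that preserves every leaf moves a point of intersection to any given point of $L$. This proves \eqref{transv}.
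\end{proof}

For Theorem \ref{thm:five} we use Barden's classification \cite{Bar} in the following form (see also \cite{Gei}). If a closed simply connected five-manifold is spin$^c$, then its second homology group is $\Z^r\oplus B\oplus B$ for some finite abelian group $B$. The manifold is determined up to diffeomorphism by this group and by whether or not it is spin.

\begin{proof}[Proof of Theorem \ref{thm:five}]
If $M$ has a strong symplectic foliation, then $TM$ is the sum of a trivial line bundle and the symplectic vector bundle $T\F$. So $c_1(T\F)$ is an integral lift of $w_2(M)$.

For the converse, carry out the construction of Theorem \ref{thm:group} with $n=2$ and the empty presentation of the trivial group. Use K3 summands, glued compatibly with spin structures, in every sum except the last. In the last sum use an arbitrary summand $E$, and call the result $X_E$. It is simply connected.

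By \eqref{eq:rel}, $H_1(Y)\simeq H_1(\Sigma)$ is free. So the closed oriented three-manifold $Y$ has torsion-free homology, and so does $X_0=Y\times\bT^2$. Also, $X_0$ is parallelizable. Proposition \ref{prop:kill} and Lemma \ref{lem:sum}\eqref{sum2} now give
\begin{equation}\label{eq:XE}
H_2(X_E)\simeq\Z^{\beta+b_2(E)}
\end{equation}
for an integer $\beta$ that is independent of $E$. If $E$ is spin, we can take $X_E$ to be spin. If $E$ is the blow-up of a summand at a point away from the torus, then $X_E$ is not spin, since $w_2$ is non-zero on the exceptional sphere. We will show that $b:=\beta+3$ has the required property.

Let $M$ be spin$^c$ with $b_2(M)\geq b$, and let $B\oplus B$ be the torsion subgroup of $H_2(M)$. Put $\delta=0$ if $M$ is spin and $\delta=1$ otherwise, and put
\[r:=b_2(M)-\beta-2-\delta\geq0.\]
Lemma \ref{lem:mon} below provides a spin summand $E_0$, a domain $F\subset E_0$, and a symplectomorphism $\varphi$ of $F$ for these $r$ and $B$. Let $E=E_0$ if $\delta=0$. If $\delta=1$, let $E$ be a small blow-up of $E_0$ away from $F$ and the torus. Then $X_E$ contains $\bS^1\times F$ with its product structure. Let $X^-$ be the closure of the complement of $\bS^1\times F$, and define
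\[X_\varphi:=X^-\cup F_\varphi,\qquad F_\varphi:=([0,1]\times F)/\big((1,e)\sim(0,\varphi(e))\big).\]
The symplectic form of $F$ descends to a closed form on $F_\varphi$. Since $\varphi$ is the identity near $\partial F$, this form and the foliation of $F_\varphi$ by fibers extend the strong symplectic foliation on $X^-$.

Since $F$ is simply connected, both $F_\varphi$ and $\bS^1\times F$ have fundamental group $\Z$, and the two maps from $\pi_1(\bS^1\times\partial F)$ agree. So $X_\varphi$ is simply connected. Since $\partial F$ is a homology sphere, we have $H_2(\bS^1\times\partial F)=0$, and $H_1(\bS^1\times\partial F)\to H_1(F_\varphi)$ is an isomorphism. The Mayer--Vietoris and Wang sequences give
\begin{equation}\label{eq:Xphi}
H_2(X_\varphi)\simeq H_2(X^-)\oplus\coker\big(\varphi_*-1:H_2(F)\to H_2(F)\big).
\end{equation}
The same formula holds with the identity in place of $\varphi$. Comparing it with \eqref{eq:XE}, we see that $H_2(X^-)$ is free of rank $\beta+b_2(E)-b_2(F)=\beta+2+\delta$. Therefore
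\[H_2(X_\varphi)\simeq\Z^{\beta+2+\delta+r}\oplus B\oplus B\simeq H_2(M).\]

By \eqref{eq:Xphi}, $H_2(X_\varphi)$ is generated by classes in $X^-$ and classes in a fiber $F$. The class $w_2$ vanishes on the latter because $F$ is spin, and on the former it agrees with $w_2(X_E)$. So $X_\varphi$ is spin exactly when $\delta=0$. It is spin$^c$ by the first paragraph of the proof. By Barden's classification, $X_\varphi$ is diffeomorphic to $M$.

Removing $\bS^1\times F$ does not disconnect any leaf, because $\partial F$ is connected. So Lemma \ref{lem:dense} shows that all leaves of $X_\varphi$ are dense. The region $V\times I$ and the closed transversal used in the proof of Theorem \ref{thm:group} lie in $X^-$, and properties \eqref{kernel} and \eqref{transv} follow as they did there.
\end{proof}

We still have to supply the symplectomorphisms used above. They are products of Dehn twists in a Milnor fiber inside an elliptic surface. Such Milnor fibers are a standard source of monodromy for elliptic surfaces; see for instance \cite{Lon}.

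\begin{lemma}\label{lem:mon}{\rm(Monodromy with prescribed cokernel)}
Let $r\geq0$ and let $B$ be a finite abelian group. There are a spin summand $(E,T)$, a compact four-dimensional submanifold $F\subset E\setminus T$, and a symplectomorphism $\varphi$ of $F$ equal to the identity near $\partial F$, such that
\begin{enumerate}
\item $F$ is simply connected, $\partial F$ is an integral homology sphere, and $b_2(E)=b_2(F)+2$, and
\item the cokernel of $\varphi_*-1$ on $H_2(F)$ is $\Z^r\oplus B\oplus B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an even integer $m\geq2$ so large that $8m\geq r$ and $B\simeq\bigoplus_{i=1}^{m-1}\Z/n_i$ for some integers $n_i\geq1$.

Let $F$ be the Milnor fiber of $f=\xi^2+\eta^3+\zeta^{6m-1}$. It is simply connected, and its boundary is the homology sphere $\Sigma(2,3,6m-1)$. The lattice $\Lambda=H_2(F)$ is even and unimodular, of rank $12m-4$ and signature $-8m$ (see \cite{Mil,GS}). Hence
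\[\Lambda\simeq m(-E_8)\oplus(m-1)(H\oplus H),\]
where $H$ is the hyperbolic plane.

To embed $F$, regard $\C^3$ as an open subset of the $\C P^2$-bundle that compactifies $\mathcal O(3m)\oplus\mathcal O(2m)\to\C P^1$, with base coordinate $\zeta$. Let $E$ be the closure of $\{f=t\}$ for a small $t\neq0$. As a section of $\mathcal O(6m)$, the polynomial $t-\zeta^{6m-1}$ has $6m$ simple zeros, one of them at infinity. So $E$ is a smooth Weierstrass elliptic surface with a section and $6m$ cuspidal fibers. It is therefore the surface $E(m)$, which is simply connected, has $b_2=12m-2$, and is spin because $m$ is even \cite[Chapter 3]{GS}.

The $\C P^2$-bundle has a K\"ahler form that is a constant multiple of the standard form near $0\in\C^3$. Indeed, any K\"ahler form has a local potential $\psi\geq c|\cdot|^2$ with $\psi(0)=0$ and $c>0$, and near $0$ we may replace $\psi$ by a regularized maximum of $\psi$ and $\frac c2|\cdot|^2+\eps$ for a small $\eps>0$. If $t$ is small enough, the intersection of $E$ with a small ball about $0$ is then $F$, with its standard symplectic form up to scale. Let $T$ be a regular elliptic fiber disjoint from this ball, and rescale so that $T$ has area one. The section shows that $E\setminus T$ is simply connected. This proves (1).

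The vanishing cycles of a Morsification of $f$ are Lagrangian spheres in the completion of $F$ \cite[Section 2]{Kea}, and the Liouville flow moves them into the interior of $F$. The symplectic Dehn twist along such a sphere acts on $\Lambda$ by the Picard--Lefschetz reflection \cite{Sei}. So every element of the monodromy group $\Gamma\subset O(\Lambda)$ of $f$ is induced by a symplectomorphism of $F$ that is the identity near $\partial F$.

The group $\Gamma$ is determined by a theorem of Ebeling (\cite{Ebe}; see also \cite[Theorem 34]{Ebe2}). For an isolated surface singularity in $\C^3$ that is not of hyperbolic type $T_{p,q,r}$, the monodromy group consists of all isometries of the Milnor lattice that act trivially on the discriminant group and have real spinor norm $1$. Here the spinor norm is normalized to be $1$ on reflections in vectors of negative square. The theorem applies to $f$, since a hyperbolic singularity has positive index one, whereas $\Lambda$ has positive index $2m-2\geq2$. As $\Lambda$ is unimodular, $\Gamma$ contains all reflections in vectors of square $-2$, and all isometries of $\Lambda$ in the identity component of $O(\Lambda\otimes\R)$.

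We now define an element of $\Gamma$ that preserves the above decomposition of $\Lambda$. Write the $i$-th copy of $H\oplus H$ as $\Z^2\oplus(\Z^2)^*$, and act on it by
\[A_i\oplus(A_i^{T})^{-1},\qquad A_i=\begin{pmatrix}0&-1\\1&2-n_i\end{pmatrix}\in SL_2(\Z).\]
This isometry is in the identity component because $SL_2(\R)$ is connected. The matrix $A_i-1$ has determinant $n_i$ and has an entry equal to $1$, so its cokernel is $\Z/n_i$. The same holds for $(A_i^T)^{-1}-1$. These blocks together contribute $B\oplus B$ to the cokernel.

The lattice $m(-E_8)$ has a basis $e_1,\dots,e_{8m}$ of vectors of square $-2$. Let $s_i(e)=e+(e\cdot e_i)e_i$ be the corresponding reflections, and act by $s_1\cdots s_j$ with $j=8m-r$. Then
\[(s_1\cdots s_j-1)e=\sum_{i\leq j}k_ie_i,\qquad k_i=e\cdot e_i+\sum_{i<i'\leq j}k_{i'}\,(e_{i'}\cdot e_i).\]
By unimodularity, $(e\cdot e_i)_{i\leq j}$ takes every value in $\Z^j$. The system above is triangular, so $(k_i)_{i\leq j}$ does too. Hence the image of $s_1\cdots s_j-1$ is the span of $e_1,\dots,e_j$, and the cokernel is $\Z^r$. A symplectomorphism $\varphi$ that induces the resulting element of $\Gamma$ satisfies (2).
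\end{proof}

\begin{remark}{\rm(Limits of the results)}
Theorem \ref{thm:group} fails for $n=1$ by Proposition \ref{prop:nov}. It also fails for real analytic foliations, which by Haefliger's theorem \cite{Hae} have no contractible closed transversals. We have not tried to estimate the constant $b$, and Theorem \ref{thm:five} leaves open the manifolds with $b_2<b$. In all our examples some leaf contains a closed symplectic torus, so $[\om]\neq0$. In particular, the construction does not decide whether $\bS^5$ has a strong symplectic foliation.
\end{remark}

\end{document}
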